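\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}[section]
\newtheorem{proposition}[fact]{Proposition}
\newtheorem{lemma}[fact]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[fact]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Dyes}{\mathcal{D}_{yes}}
\newcommand{\Dno}{\mathcal{D}_{no}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\dist}{\mathrm{dist}}

\title{A short proof that Boolean function monotonicity testing\\
requires $n^{1/2}$ non-adaptive queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

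\begin{document}
\maketitle

\begin{abstract}
We give a short, elementary proof that a non-adaptive algorithm with two-sided error needs $\Omega(n^{1/2})$ queries to tell monotone $n$-variable Boolean functions from those that are $1/1600$-far from monotone. This contains the $\Omega(n^{1/2-c})$ bound of Chen, De, Servedio and Tan, and removes the logarithmic loss from the later bound of Chen, Waingarten and Xie. With one more lemma, the same hard functions give an $\Omega(n^{1/2}/\log n)$ bound for adaptive algorithms.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

A function $f:\zo^n\to\zo$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\le y$ coordinatewise. Let $\dist(f)$ be the smallest fraction of the values of $f$ that must be changed to make it monotone, and call $f$ \emph{$\kappa$-far from monotone} if $\dist(f)>\kappa$. The testing problem of Goldreich et al.~\cite{GGL00} is the following:

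\begin{quote}
\it Using few queries to $f$, accept each monotone $f$ and reject each $f$ that is $\kappa$-far from monotone, erring with probability at most $1/3$ in either case.
\end{quote}

A tester is \emph{non-adaptive} if it chooses all its queries before seeing any answer. For constant $\kappa$, Khot, Minzer and Safra~\cite{KMS15} gave such a tester with $\tilde O(n^{1/2})$ queries. Fischer et al.~\cite{FLN02} proved an $\Omega(n^{1/2})$ lower bound for non-adaptive testers that never reject a monotone function, but only $\Omega(\log n)$ when both kinds of error are allowed. The latter bound was raised to $\tilde\Omega(n^{1/5})$ in \cite{CST14}. Chen, De, Servedio and Tan~\cite{CDST15} then showed that for every $c>0$ there is a $\kappa(c)>0$ for which $\Omega(n^{1/2-c})$ non-adaptive queries are needed, and conjectured that the right lower bound is $\Omega(n^{1/2})$. Chen, Waingarten and Xie~\cite{CWX17} reached $\tilde\Omega(n^{1/2})$.

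Our purpose is to give a simpler proof of the theorem of \cite{CDST15}. The proof yields more, since neither the exponent nor the distance depends on $c$.

\begin{theorem}\label{thm:main}
Let $\kappa=1/1600$. Every non-adaptive algorithm that tests whether $f:\zo^n\to\zo$ is monotone or $\kappa$-far from monotone makes $\Omega(n^{1/2})$ queries.
\end{theorem}

For adaptive testers, the bounds $\tilde\Omega(n^{1/4})$ of Belovs and Blais~\cite{BB16} and $\tilde\Omega(n^{1/3})$ of \cite{CWX17} were followed by the $\Omega(n^{1/2-c})$ bound of Chen, Chen, Cui, Pires and Stockwell~\cite{CCC25}, where $\kappa$ again depends on $c$. As a by-product we improve this too.

\begin{theorem}\label{thm:adaptive}
For the same $\kappa$, every algorithm for this problem, adaptive or not, makes $\Omega(n^{1/2}/\log n)$ queries.
\end{theorem}

To our knowledge both bounds are new.

\subsection{Previous work: the \cite{CDST15}, \cite{CWX17} and \cite{CCC25} lower bounds}

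All three papers use Yao's method, as we do. They construct a distribution $\Dyes$ over monotone functions and a distribution $\Dno$ over functions that are often far from monotone, and show that few queries cannot tell them apart.

In \cite{CDST15} the functions are linear threshold functions whose random weights have many matching moments. The analysis needs the classical moment problem, two applications of Lindeberg's method, and a geometric pruning of the query set. (That proof applies even to inputs promised to be linear threshold functions. Ours does not.)

The simplest earlier proofs we know are those of \cite{CWX17} and \cite{CCC25}. Following \cite{BB16}, they use Talagrand's random DNFs~\cite{Tal96}. A point that satisfies exactly one of $2^{\sqrt n}$ random terms is sent to a cell belonging to that term, possibly through further levels of clauses and terms, and each cell carries its own simple random function. The method is to give the tester a stronger oracle that reveals cells, to show that ``bad'' outcomes of this oracle are rare, and to compare the probabilities of each remaining outcome under $\Dyes$ and $\Dno$. An outcome is bad, for instance, if a query stays in a cell while flipping more than $\sqrt n\log n$ new coordinates. This cutoff costs a logarithm.

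We borrow two things from this line of work. One is the use of exponentially many random tests of size about $\sqrt n$, with the function truncated by Hamming weight. The other, from \cite{CCC25}, is a single secret variable shared by all cells of a no-function, together with the observation that the tester learns nothing until it flips that variable inside a cell.

\subsection{Our approach and techniques}

\noindent{\bf (1): Threshold gates with random tie-breaking.}
We replace Talagrand's terms by threshold gates. A gate reads $3m$ random variables, where $m\approx\sqrt n/8$. It fires if more than $2m$ of them equal $1$, and it does not fire if fewer than $2m$ do. If exactly $2m$ do, it looks up the string it has read in a random table. Such a gate is monotone whatever the table is, and a yes-function is an OR of these gates. A no-function is the same, except that the tables are also indexed by the secret variable $x_s$.

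\medskip
\noindent{\bf (2): The secret variable is just one more input.}
The two cases look exactly alike unless some gate is tied on two queries that agree on its $3m$ inputs and disagree on $x_s$. The inputs and $s$ are $3m+1$ independent uniform indices, so $s$ is no more likely than any other of them to be the only index separating two queries. By Bondy's theorem~\cite{Bon72}, at most $k$ indices can play this role for $k$ queries. This gives a bound of $q/m$ on the advantage of $q$ queries. (Such leave-one-out counting is familiar from learning theory~\cite{HLW94}.) The argument needs no stronger oracle, no classification of outcomes, and no estimate of distances between queries.

\subsection{Organization}

Sections~\ref{sec:prelim}--\ref{sec:together} contain the whole proof of Theorem~\ref{thm:main}. The only outside facts they use are the central limit theorem for coin tosses and error reduction by majority vote. Section~\ref{sec:adaptive}, which is not needed for Theorem~\ref{thm:main}, proves Theorem~\ref{thm:adaptive}.

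\section{Preliminaries}\label{sec:prelim}

Random objects are in boldface, $[n]=\{1,\dots,n\}$, and $|x|$ is the number of ones in a string $x$. We call $x\in\zo^n$ \emph{low} if $|x|\le n/2$. For a tuple $T=(t_1,\dots,t_k)\in[n]^k$, with repetitions allowed, we write $x_T=(x_{t_1},\dots,x_{t_k})$. An \emph{edge in direction $i$} is a pair of strings that differ only in coordinate $i$.

Throughout, $n$ is sufficiently large and
\[
\kappa=\frac1{1600},\qquad
m=\Big\lfloor\frac{\sqrt n}{8}\Big\rfloor,\qquad
\beta=\binom{3m}{2m}2^{-3m},\qquad
N=\Big\lceil\frac1{4\beta}\Big\rceil .
\]
Since $\beta\le1/2$, we have
\begin{equation}\label{eq:N}
(N-1)\beta\le 1/4\le N\beta\le1 .
\end{equation}

\begin{fact}[Bondy \cite{Bon72}]\label{fact:bondy}
A set $V\subseteq\zo^k$ contains edges in at most $|V|$ different directions.
\end{fact}

\begin{proof}
Choose one edge of $V$ in each direction that occurs. A cycle in the cube uses every direction an even number of times, so the chosen edges form a forest on $V$.
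\end{proof}

\begin{fact}\label{fact:tail}
Let $x$ be low, and let $\bT\in[n]^{3m}$ and $\bU\in[n]^{3m+1}$ be uniform. Then
\[
\Pr\big[|x_{\bT}|\ge2m\big]\le2\beta
\qquad\text{and}\qquad
\Pr\big[|x_{\bU}|\ge2m\big]\le3\beta .
\]
\end{fact}

\begin{proof}
The bits read are independent, and each is $1$ with probability at most $1/2$, so it suffices to treat fair bits. Let $p_k=\binom{3m}{k}2^{-3m}$. Then $p_{2m}=\beta$, and $p_{k+1}/p_k=(3m-k)/(k+1)\le1/2$ for $2m\le k<3m$. This gives the first bound. One extra bit increases the probability by $p_{2m-1}/2=\beta m/(m+1)\le\beta$.
\end{proof}

\section{The $\Dyes$ and $\Dno$ distributions}\label{sec:dist}

Draw the following objects uniformly and independently:
\begin{itemize}
\item tuples $\bT_1,\dots,\bT_N\in[n]^{3m}$, called \emph{gates}, and a \emph{secret} index $\bs\in[n]$;
\item tables $\ba_j:\zo^{3m}\to\zo$ and $\bb_j:\zo^{3m}\times\zo\to\zo$, for each $j\in[N]$.
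\end{itemize}
The functions $\ff\sim\Dyes$ and $\bg\sim\Dno$ both equal $1$ on every point that is not low. For low $x$,
\begin{align*}
\ff(x)=1&\iff |x_{\bT_j}|+\ba_j(x_{\bT_j})>2m\ \text{ for some } j\in[N],\\
\bg(x)=1&\iff |x_{\bT_j}|+\bb_j(x_{\bT_j},x_{\bs})>2m\ \text{ for some } j\in[N].
\end{align*}
Note that the $j$th table matters at $x$ only if $x$ is low and $|x_{\bT_j}|=2m$. In this section we prove the two properties that Yao's method requires.

\begin{proposition}[The ``yes'' functions]\label{prop:yes}
The function $\ff$ is always monotone.
\end{proposition}

\begin{proposition}[The ``no'' functions]\label{prop:no}
The function $\bg$ is $\kappa$-far from monotone with probability at least $3\kappa$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:yes}}

Let $x\le y$. If $y$ is not low then $\ff(y)=1$. Otherwise both points are low, and for each $j$ either $y_{\bT_j}=x_{\bT_j}$ or $|y_{\bT_j}|\ge|x_{\bT_j}|+1$. In both cases
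$|y_{\bT_j}|+\ba_j(y_{\bT_j})\ge|x_{\bT_j}|+\ba_j(x_{\bT_j})$, so $\ff(y)\ge\ff(x)$. \qed

\subsection{Proof of Proposition \ref{prop:no}}

Fix $\bs=s$. Consider the edges $x<y$ in direction $s$ with $n/2-\sqrt n\le|x|\le n/2-1$; both endpoints are low. By the central limit theorem, their share of the $2^{n-1}$ edges in direction $s$ tends to $\Pr[-2\le\mathcal N(0,1)\le0]>1/3$. So there are at least $2^n/6$ of them.

Fix one such edge, and let $E_j$ be the event that
\begin{enumerate}
\item[(i)] $x_{\bT_j}=y_{\bT_j}$, and this string has weight $2m$;
\item[(ii)] $|y_{\bT_k}|<2m$ for all $k\ne j$; and
\item[(iii)] $\bb_j(x_{\bT_j},0)=1$ and $\bb_j(x_{\bT_j},1)=0$.
\end{enumerate}
The events $E_1,\dots,E_N$ are disjoint, and each implies that the edge is \emph{violated}: $\bg(x)=1$ and $\bg(y)=0$.

Condition (i) says that $2m$ entries of $\bT_j$ point to ones of $x$ and the other $m$ point to zeros of $y$. Its probability is
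\[
\binom{3m}{2m}\Big(\frac{|x|}{n}\Big)^{2m}\Big(\frac{n-|y|}{n}\Big)^{m}
\ge\beta\Big(1-\frac2{\sqrt n}\Big)^{2m}
\ge\beta\Big(1-\frac{4m}{\sqrt n}\Big)\ge\frac\beta2 .
\]
Condition (ii) is independent of (i). By Fact~\ref{fact:tail} and \eqref{eq:N} it has probability at least $1-2\beta(N-1)\ge1/2$. Given all the gates, (iii) has probability $1/4$. The edge is therefore violated with probability at least $N\beta/16\ge1/64$.

The edges in direction $s$ are disjoint, and a monotone function must differ from $\bg$ at an endpoint of each violated edge. Hence $\E[\dist(\bg)]\ge\frac16\cdot\frac1{64}>4\kappa$. The proposition follows because $\E[\dist(\bg)]\le\kappa+\Pr[\dist(\bg)>\kappa]$. \qed

\section{A lower bound against fixed query sets}\label{sec:fixed}

The term ``dangerous'' in the next definition is taken from \cite{CCC25}.

\begin{definition}[Dangerous coordinates]
Points $x,y$ \emph{collide at} $T\in[n]^{3m}$ if both are low, $x_T=y_T$, and $|x_T|=2m$. For $Q\subseteq\zo^n$, let $D_T(Q)$ be the set of $i\in[n]$ such that $x_i\ne y_i$ for some $x,y\in Q$ that collide at $T$. The \emph{dangerous set} of $Q$ is $\bD(Q)=\bigcup_{j\in[N]}D_{\bT_j}(Q)$. It depends only on $Q$ and the gates.
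\end{definition}

We show that the answers to $Q$ are useless unless the secret is dangerous, and then that the secret is rarely dangerous.

\begin{lemma}\label{lem:same}
Fix $Q$, and fix outcomes $T_1,\dots,T_N,s$ of the gates and the secret for which $s\notin\bD(Q)$. Then, over the choice of the tables, $\ff|_Q$ and $\bg|_Q$ have the same distribution.
\end{lemma}

\begin{proof}
For each $j$ and each $z\in\zo^{3m}$ of weight $2m$, all low $x\in Q$ with $x_{T_j}=z$ have the same bit $x_s$. Call this bit $c_j(z)$. Put $c_j(z)=0$ if there is no such $x$ or if $|z|\ne2m$. Couple the tables by setting $\ba_j(z)=\bb_j(z,c_j(z))$. The tables $\ba_j$ are still uniform and independent, and now $\ff=\bg$ on $Q$.
\end{proof}

\begin{lemma}\label{lem:key}
If $Q$ is a fixed set of at most $q$ points, then $\Pr[\bs\in\bD(Q)]\le q/m$.
\end{lemma}

\begin{proof}
Fix $j$. The concatenation $\bU=(\bT_j,\bs)$ is uniform in $[n]^{3m+1}$. Let
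\[
\bV=\big\{x_{\bU}\ :\ x\in Q\text{ is low and }|x_{\bU}|\ge2m\big\}\subseteq\zo^{3m+1}.
\]
If $\bs\in D_{\bT_j}(Q)$, then $\bV$ contains an edge in the last direction. Let $p$ be the probability that $\bV$ contains such an edge. Permuting the entries of $\bU$ preserves its distribution and permutes the coordinates of $\bV$, so each of the $3m+1$ directions occurs in $\bV$ with this same probability. By Facts~\ref{fact:bondy} and~\ref{fact:tail},
\[
(3m+1)\,p=\E\big[\text{number of directions in which $\bV$ contains an edge}\big]\le\E\big[|\bV|\big]\le3\beta q .
\]
Thus $p\le\beta q/m$. A union bound over $j$ gives $\Pr[\bs\in\bD(Q)]\le N\beta q/m\le q/m$.
\end{proof}

\section{Putting the pieces together}\label{sec:together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a tester, run it a constant number of times and take the majority, so that its error is at most $\kappa$. Let $q$ be the resulting number of queries. By Propositions~\ref{prop:yes} and~\ref{prop:no}, it rejects $\ff$ with probability at most $\kappa$ and rejects $\bg$ with probability at least $3\kappa(1-\kappa)\ge2\kappa$. Some setting of its coins therefore gives a deterministic $q$-query algorithm $A$ with
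\begin{equation}\label{eq:adv}
\Pr[A\text{ rejects }\bg]-\Pr[A\text{ rejects }\ff]\ge\kappa .
\end{equation}
If the tester is non-adaptive, then $A$ queries a fixed set $Q$. The left side of \eqref{eq:adv} is at most $\Pr[\bs\in\bD(Q)]$ by Lemma~\ref{lem:same}, and so at most $q/m$ by Lemma~\ref{lem:key}. Hence $q\ge\kappa m=\Omega(n^{1/2})$.
\end{proof}

\section{Going beyond non-adaptive algorithms}\label{sec:adaptive}

A deterministic adaptive algorithm with $q$ queries has at most $2^q$ possible query sets. We can handle them all by a union bound, because a large dangerous set is exponentially unlikely. The spanning forest in the next proof follows the one-sided lower bound of \cite{FLN02}.

\begin{lemma}\label{lem:large}
If $Q$ is a fixed set of at most $q$ points, where $q\ge1$, then for every $\delta>0$,
\[
\Pr\big[|\bD(Q)|\ge\delta n\big]\le q^{2q}e^{-2\delta m}.
\]
\end{lemma}

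\begin{proof}
First consider a single gate $\bT$. Let $F$ be a nonempty set of pairs of low points, and let $\Delta(F)$ be the set of coordinates on which some pair in $F$ differs. Fix a point $x$ in one of the pairs, and let $un$ and $vn$ be the numbers of ones and zeros of $x$ outside $\Delta(F)$. Then $u\le1/2$ and $u+v=1-|\Delta(F)|/n$. If every pair in $F$ collides at $\bT$, then $\bT$ avoids $\Delta(F)$ and $|x_{\bT}|=2m$. The probability of this is
\begin{equation}\label{eq:onegate}
\binom{3m}{2m}u^{2m}v^m=\beta\,(2u)^m(4uv)^m\le\beta\,(u+v)^{2m}\le\beta\, e^{-2m|\Delta(F)|/n}.
\end{equation}

Call a list $(F_1,\dots,F_k)$ of disjoint nonempty sets of pairs a \emph{witness} if their union is a forest on the low points of $Q$ and $\sum_r|\Delta(F_r)|\ge\delta n$. There are at most $q^{2q}$ witnesses. Indeed, after rooting each tree, a witness is specified by giving for each point its parent and the index $r\le q$ of the set containing that pair; a root names itself and the index $1$.

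A witness is \emph{realized} if there are distinct $j_1,\dots,j_k\in[N]$ such that, for each $r$, every pair in $F_r$ collides at $\bT_{j_r}$. By \eqref{eq:onegate}, the independence of the gates and \eqref{eq:N}, a given witness is realized with probability at most
\[
N^k\prod_{r=1}^k\beta\, e^{-2m|\Delta(F_r)|/n}\le e^{-2\delta m}.
\]

It remains to show that some witness is realized whenever $|\bD(Q)|\ge\delta n$. Join two distinct low points of $Q$ if they collide at some gate, and take a spanning forest $F$ of this graph, with one tree for each component. If two joined points differ in coordinate $i$, then so does some pair on the path between them in $F$. Hence $\bD(Q)\subseteq\Delta(F)$. Assign each pair in $F$ to one gate at which it collides. Grouping the pairs by gate gives a realized witness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adaptive}]
As in Section~\ref{sec:together}, we obtain a deterministic algorithm $A$ satisfying \eqref{eq:adv}. It is now a decision tree of depth at most $q$. Let $Q_\ell$ be the set of queries on the path to a leaf $\ell$, and call $\ell$ \emph{safe} if $\bs\notin\bD(Q_\ell)$.

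Fix the gates and the secret. Whether a function reaches $\ell$ depends only on its values on $Q_\ell$. So by Lemma~\ref{lem:same}, $\ff$ and $\bg$ reach each safe leaf with the same probability. They therefore also give the unsafe leaves the same total probability, and this total bounds the difference between their rejection probabilities. Averaging over the gates and the secret, we get
\[
\kappa\le\Pr[\ff\text{ reaches an unsafe leaf}].
\]
By Lemma~\ref{lem:large} with $\delta=\kappa/2$, except with probability $2^qq^{2q}e^{-\kappa m}$ every leaf has $|\bD(Q_\ell)|<\kappa n/2$. The index $\bs$ is uniform and independent of the gates and the tables $\ba_j$, which determine both these sets and the leaf reached by $\ff$. Consequently
\[
\kappa\le\kappa/2+(2q^2)^q\,e^{-\kappa m}.
\]
This gives $q\ln(2q^2)\ge\kappa m-\ln(2/\kappa)$, and so $q=\Omega(n^{1/2}/\log n)$.
\end{proof}

\end{document}
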